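\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cC}{\mathcal C}
\title{Polynomial Zero Bounds for Multiscale Sigmoid Sums\\ with Unrestricted Real Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The number of real zeros of a sum of sigmoids governs how often a shallow neural network can change its decision along a line. For \(n\) logistic or hyperbolic tangent units with arbitrary real weights, the available bounds are exponential in \(n\). We prove the bound \(n^C\), with an absolute constant \(C\) and no assumption on the size, separation, or rationality of the parameters. The main step is a pointwise coefficient bound: at every point, some derivative of polynomially high order controls the coefficients at all scales. It follows from power-sum estimates, Gaussian wave packets, and a M\"obius sieve that removes resonances between scales. Rolle's theorem then returns from high derivatives to the function. As applications, we bound the area of decision boundaries in every input dimension and show that a difference of two products of \(n\) binomials has polynomially many real roots, whatever the degrees.
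\end{abstract}

\section{Introduction}

Let \(\sigma(t)=(1+e^{-t})^{-1}\). Along any line in its input space, a network with one hidden layer of \(n\) logistic or hyperbolic tangent units has the form
\[
f(x)=a_0+\sum_{j=1}^n a_j\,\sigma\bigl(w_j(x-c_j)\bigr).
\]
Each unit makes one monotone transition, so one expects few oscillations. Two kinds of cancellation make this hard to prove. Units with nearly equal parameters can cancel to high order when their coefficients are large. Units at different scales can also interact, because their complex poles lie on arithmetic progressions that overlap when the slopes are nearly commensurable.

Let \(Z(n)\) be the largest number of real zeros of a nonzero function of this form. Clearing denominators produces an exponential sum with \(2^n\) terms, so \(Z(n)\le 2^n-1\). To our knowledge, no subexponential bound valid for all weights was known. We prove
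\[
Z(n)\le n^C\qquad(n\ge2),
\]
with zeros counted with multiplicity. The exponent is absolute but very large.

The strategy comes from Li and Wang \cite{LW}, who proved inverse inequalities for multiscale sums with separated scales and centers. They differentiate until cancellation between scales is under control, treat the more distant poles as a perturbation that shrinks with the order, and then descend from the high derivative to the function. Their derivative order depends on the separation. We establish a pointwise coefficient bound at an order polynomial in \(n\), without separation, and descend by Rolle's theorem in place of Sobolev interpolation.

At a fixed point, a high derivative of a unit is described by a few poles if the center is close relative to the unit's width, and by a few exponentials if it is very distant. The difficulty lies in the intermediate range. We test intermediate units at prime multiples of their pole spacing or of their frequency, and remove the remaining resonances by M\"obius inversion.

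\subsection{Relation to earlier zero estimates}

Bounds uniform in the weights usually rest on Khovanskii's theory \cite{Kh}, which contributes a factor \(2^{n(n-1)/2}\); see \cite{BS,Gh}. In their comparison of shallow and deep classifiers, Bianchini and Scarselli \cite{BS} obtained a polynomial bound on the Betti numbers of decision regions for shallow arctangent networks, while their bound for the hyperbolic tangent is exponential. Our theorem closes this gap for one input variable.

The closest result is due to Lezeau and Lotz \cite{LL}. For rational first-layer weights, they bound zeros along lines, Gauss-map degrees, and tube volumes polynomially in the width, at fixed dimension and fixed lattice constant. The lattice constant is the largest weight after clearing denominators, and can be exponential in the bit length of the weights. Our zero bound has no such parameter and covers irrational weights.

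Binyamini, Kiro, Logunov, Novikov, and Zakharov \cite{BKLNZ} recently obtained polynomial bounds for sums of real powers of polynomials. Their Wronskian argument uses the rationality of the logarithmic derivatives of the summands, which fails for sigmoids. Koiran, Portier, and Tavenas \cite{KPT} used Wronskians to bound the real roots of a sum of \(k\) products of powers of \(m\) polynomials with \(t\) monomials by \(t^{O(mk^2)}\). Corollary 4.2 makes the dependence on \(m\) polynomial when \(k=t=2\).

Several ingredients have earlier sources. Fefferman \cite{Fe} used progressions of poles to identify networks, and Bioli, Gonnella, Marcati, and Pichi \cite{BGMP} treat coalescing hyperbolic tangent units by divided differences. Lemma 3.2 is a variant of Tur\'an's power-sum method \cite{Tu}, and Lemma 3.3 is a Markov inequality of a standard kind \cite{BE}. Lemma 3.4 is a Vinogradov-type counting argument, and the truncated M\"obius sum is the classical mollifier for the zeta function \cite{IK}.

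Section 2 states the main theorems and gives examples. Section 3 proves the coefficient bound and deduces the zero bound. Section 4 contains the applications, and Section 5 lists remaining questions.

\section{Kernel sums, configurations, and zero bounds}

It is convenient to work with \(\varphi(t)=(e^t-1)^{-1}\), which satisfies
\[
\varphi(t)+\varphi(-t)=-1,\qquad \sigma(-t)=\varphi(t)-2\varphi(2t). \tag{1}
\]

\begin{definition}[Kernel sums]
The class \(\mathcal V_n\) consists of the meromorphic functions
\[
f(x)=a_0+\sum_j a_j\,\varphi\bigl(w_j(c_j-x)\bigr),\qquad w_j>0,\quad a_j,c_j\in\mathbb R,
\]
with at most \(n\) summands, called \emph{atoms}. We take the pairs \((w_j,c_j)\) distinct and their coefficients nonzero.
\end{definition}

\begin{theorem}[Polynomial zero bound]
There is an absolute constant \(C\) with the following property. Let \(n\ge2\), let \(f\in\mathcal V_n\) be nonconstant, let \(0\le k_0\le n\), and let \(p\) be a real polynomial of degree at most \(n\). Then \(f^{(k_0)}-p\) has at most \(n^C\) real zeros, counted with multiplicity.
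\end{theorem}

Since the classes increase with \(n\), we assume through Section 3 that \(n\) exceeds a large absolute constant, and put
\[
K=n^{130},\qquad P=3nK,\qquad N=n^{10^6}.
\]
The letters \(C\) and \(\kappa\) denote positive absolute constants that may change. The \emph{\(\delta\)-components} of a finite set are the components of the graph joining points at distance at most \(\delta\). The \emph{logarithmic distance} between nonzero complex numbers is \(|\operatorname{Log}(z/z')|\).

Join two atoms if \(|\log(w_j/w_{j'})|\le1/N\) and \(\min(w_j,w_{j'})|c_j-c_{j'}|\le1/N\). Call the resulting components \emph{families}, and choose a member \((w_*,c_*)\) of each. The points \(c_j\) and \(c_*\pm1/w_*\) cut \(\mathbb R\) into at most \(3n+1\) open intervals. Fix one of them, \(J\).

A family and its atoms are \emph{near} if \(w_*|x-c_*|<1\) on \(J\), and \emph{far} otherwise. Set \(\omega_j=-w_j\) if the family is far and \(J\) lies to the right of \(c_*\), and \(\omega_j=w_j\) otherwise. By (1), after changing \(a_0\) and some signs, we have on \(J\)
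\[
f=a_0+\sum_j a_j\varphi(b_j),\qquad b_j=\omega_j(c_j-x),\qquad
\begin{cases}0<|b_j|\le2,&j\text{ near},\\ b_j\ge1/2,&j\text{ far}.\end{cases} \tag{2}
\]

A \emph{band} is an \(N^{-8}\)-component of the \(\omega_j\) in logarithmic distance. A \emph{group} \(B\) consists of all near atoms, or all far atoms, of one band, and \(\omega_B\) is a fixed element of that band. Put \(\chi_{j\beta}=b_j^\beta\) for near atoms and \(\chi_{j\beta}=e^{-(N+\beta)b_j}\) for far atoms. Define the coefficient norm \(\mathcal E_k\ge0\) by
\[
\mathcal E_k(x)^2=\sum_B\omega_B^{2k}\sum_{0\le\alpha,\beta<n}
\Bigl(\sum_{j\in B}a_j(\omega_j/\omega_B)^\alpha\chi_{j\beta}(x)\Bigr)^2. \tag{3}
\]
The pairs \((\omega_j,b_j)\) are distinct. Hence Lagrange interpolation gives \(\mathcal E_k(x)>0\) for every real \(x\) when \(f\) is nonconstant.

\begin{theorem}[Pointwise coefficient bound]
For every nonconstant \(f\in\mathcal V_n\) and every \(x\in J\), there is an integer \(k\in[N,2N]\) such that
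\[
|f^{(k)}(x)|\ge e^{-N^2}\mathcal E_k(x). \tag{4}
\]
\end{theorem}

\subsection{Examples and scope of the kernel class}

\begin{example}[Shallow networks]
By (1) and \(\tanh t=2\sigma(2t)-1\), a network with one input and \(n\) logistic or hyperbolic tangent units lies in \(\mathcal V_{2n}\). Thus \(Z(n)\le n^C\). Rolle's theorem extends the bound to the softplus activation \(\log(1+e^t)\), whose derivative is \(\sigma\).
\end{example}

\begin{example}[Logistic mixtures]
A mixture of \(n\) logistic densities, with arbitrary locations and scales, is the derivative of an element of \(\mathcal V_{2n}\). Taking \(k_0=2\) shows that it has at most \(n^C\) modes.
\end{example}

\section{Pointwise stability and the zero bound}

We first truncate the pole and exponential expansions of the atoms. If (4) fails, intermediate atoms must dominate over a long range of derivative orders, and their wave packet coefficients must be very small. A sieve shows that this is impossible.

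\subsection{Clusters and auxiliary estimates}

\begin{lemma}[Interpolation]
Let \(Z\subset\mathbb C^d\), \(d\in\{1,2\}\), have at most \(p\le N\) points, with coordinates of modulus at most \(N\). Let \(\Phi\) be holomorphic and bounded by \(1\) on the product of the \(N^{-11}\)-neighborhoods of the coordinate projections of \(Z\). These neighborhoods may be disconnected. Then \(\Phi\) agrees on \(Z\) with a polynomial of degree less than \(p\) in each variable whose coefficients have total modulus at most \(N^{Cp}\).
\end{lemma}

\begin{proof}
Use Newton's formula in each variable. The divided differences are Cauchy integrals over the boundary of the union of the discs of radius \(N^{-11}/2\) about the nodes, so they are at most \(N^{Cp}\). The coefficients of the Newton basis obey the same bound.
\end{proof}

A \emph{power sum} is a sequence \(s_k=\sum_\nu A_\nu z_\nu^k\) with at most \(P\) terms and nonzero nodes \(z_\nu\). Its \emph{clusters} are the \(N^{-10}\)-components of the nodes in logarithmic distance. Fix a node \(z_\Gamma\) in each cluster \(\Gamma\), and let \(U_\Gamma\) be the logarithmic disc of radius \(N^{-5}\) about it. The \emph{mass} of \(\Gamma\) is
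\[
M_\Gamma=\sup\Bigl\{\Bigl|\sum_{z_\nu\in\Gamma}A_\nu\Phi(z_\nu)\Bigr|:\ \Phi\text{ holomorphic on }U_\Gamma,\ |\Phi|\le1\Bigr\}. \tag{5}
\]
The \emph{envelope} of the power sum is \(\max_\Gamma M_\Gamma|z_\Gamma|^k\). For \(0\le k\le2N\), the modulus \(|s_k|\) is at most \(2P\) times the envelope.

\begin{lemma}[Power sums]
For each cluster \(\Gamma\) and integer \(0\le k\le2N\), some integer \(k'\in[k,k+P]\) satisfies \(|s_{k'}|\ge N^{-CP}M_\Gamma|z_\Gamma|^{k'}\).
\end{lemma}

\begin{proof}
Scale so that \(z_\Gamma=1\), and put \(R(z)=\prod_{|z_\nu|>2}(1-z/z_\nu)\). Then \(|R|\ge3^{-P}\) on \(U_\Gamma\). Given \(\Phi\) as in (5), use Lemma 3.1 to interpolate \(\Phi z^{-k}/R\) on \(\Gamma\) and \(0\) at the other nodes with \(|z_\nu|\le2\). Multiplying the interpolant by \(Rz^k\) expresses the sum in (5) as a combination of \(s_k,\dots,s_{k+P}\), with coefficients of total modulus at most \(N^{CP}\).
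\end{proof}

\begin{lemma}[Markov inequality]
Let \(g(t)=\sum_{j\le n}A_je^{\lambda_jt}\), with complex \(|\lambda_j|\le L\) and \(L\ge1\). Then \(\|g'\|\le Cn^2L\|g\|\) in the supremum norm on \([-1,1]\).
\end{lemma}

\begin{proof}
Rescaling subintervals of length \(2/L\) reduces to \(L=1\). Put \(H=\max_{k<n}|g^{(k)}(0)|\). Newton interpolation of \(\lambda^k\) at the \(\lambda_j\), with the contour \(|\lambda|=2\), gives \(|g^{(k)}(0)|\le2^{k+n+1}H\). Let \(p\) be the Taylor polynomial of degree \(4n\). The polynomial Markov inequality \(\|p'\|\le(\deg p)^2\|p\|\) gives \(H\le(4n)^{2n}\|p\|\). Thus \(g-p\) and its derivative are at most \(C2^{5n}H/(4n)!\le\|p\|/2\). Applying the polynomial inequality once more proves the claim.
\end{proof}

\begin{lemma}[Resonances at primes]
Let \(\alpha\in\mathbb R\), \(M\ge1\), and \(\delta>0\). For all but at most \(1+27\delta M\) primes \(m\in[M,2M]\), every integer \(l\) with \(|m\alpha-l|<\delta\) is divisible by \(m\).
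\end{lemma}

\begin{proof}
Dirichlet's theorem gives coprime \(a,b\) with \(1\le b\le8M\) and \(|\alpha-a/b|\le1/(8Mb)\). If \(|m\alpha-l|<\delta\), then \(|ma-lb|<\delta b+1/4\). When \(ma=lb\), either \(m=b\), or \(b=1\) and \(m\mid l\). Otherwise \(\delta b>3/4\) and \(0<|ma-lb|<4\delta b/3\). This confines \(m\) to at most \(3\delta b\) classes modulo \(b\), which contain at most \(3\delta(M+b)\le27\delta M\) integers of \([M,2M]\).
\end{proof}

We also use the following consequence of Ingham's theorem \cite{In}: for large \(M\) and \(M^{2/3}\le H\le M\), the interval \([M,M+H]\) contains at least \(H/(2\log M)\) primes.

\subsection{Truncation of poles and harmonics}

Translate the point \(x\) of Theorem 2.3 to \(0\), so that \(c_j=b_j/\omega_j\). Put \(p_{jm}=(b_j+2\pi im)/\omega_j\). The partial fraction and geometric expansions of \(\varphi\) show that, for \(k\ge1\), atom \(j\) contributes to \(u_k=f^{(k)}(0)/k!\) the amount
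\[
a_j\sum_{m\in\mathbb Z}\frac{p_{jm}^{-k}}{b_j+2\pi im}
=\frac{a_j}{k!}\sum_{l\ge1}e^{-lb_j}(l\omega_j)^k, \tag{6}
\]
where the second form requires \(b_j>0\).

By the pigeonhole principle, choose \(W=[q,q+N/(10n)]\subset[N,2N]\) at distance at least \(N/(10n)\) from every \(Kb_j\). Likewise choose \(L\in[\sqrt K N^{0.4},2\sqrt K N^{0.4}]\) so that no \(b_j\) lies in \([L,(1+1/(4n))L]\). Call an atom \emph{polar} if \(b_j<L\), \emph{exponential} if \(Kb_j>q\), and \emph{intermediate} otherwise.

An \emph{atom cluster} \(\Gamma\) consists of the atoms with \(\omega_j\) in a given band and \(b_j\) in a given \(N^{-8}\)-component of \(\{b_{j'}\}\subset\mathbb R\). It lies in one of the three classes. It also lies in one group, since a cluster containing a near atom is contained in a family. Fix a member \((\omega_\Gamma,b_\Gamma)\), with center \(c_\Gamma=b_\Gamma/\omega_\Gamma\). Let \(U_\Gamma\) be the complex bidisc of radius \(N^{-5}\) about it, with logarithmic distance in \(\omega\). Define \(M_\Gamma\) as in (5), using the sums \(\sum_{j\in\Gamma}a_j\Phi(\omega_j,b_j)\).

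We bound the contribution of a cluster by its mass times the supremum on \(U_\Gamma\) of the expression for one term. The radius \(N^{-5}\) is small enough that \(k\)th powers, \(k\le2N\), change only by bounded factors. In the Gaussian series below, each exponent changes by \(O(1)\) plus an \(o(1)\) fraction of its negative quadratic part.

Let \(u_k^{\rm pol}\) collect the terms \(|m|\le K\) of the polar atoms in (6). Let \(u_k^{\rm exp}\) collect the terms \(l\le K\) of the exponential atoms, and let \(u_k^{\rm int}\) be the full contribution of the intermediate atoms. Both \(u_k^{\rm pol}\) and \(k!\,u_k^{\rm exp}\) are power sums. Denote their envelopes by \(E^{\rm pol}(k)\) and \(k!\,E^{\rm exp}(k)\), and set
\[
E^{\rm int}(k)=\max_{\Gamma\text{ intermediate}}M_\Gamma|c_\Gamma|^{-k},\qquad
E=\max(E^{\rm pol},E^{\rm int},E^{\rm exp}).
\]
Empty maxima are zero. Since \(\sum_m b/|b+2\pi im|^2\le C\) for \(b\ge1\), we have \(|u_k^{\rm int}|\le CnE^{\rm int}(k)\).

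\begin{lemma}[Truncation]
For all integers \(k\in W\),
\[
|u_k-u_k^{\rm pol}-u_k^{\rm int}-u_k^{\rm exp}|\le e^{-\kappa KN^{0.2}}E(k),
\qquad \mathcal E_k(0)\le N^{CN}E(k). \tag{7}
\]
\end{lemma}

\begin{proof}
Apply Lemma 3.4 to all ratios \(\omega_{j'}/\omega_j\), with \(\delta=N^{-8}\). All but \(n^2\) primes \(m\in(K/2,K]\) are \emph{good}: the conditions \(|m\omega_{j'}/\omega_j-l|<N^{-8}\) and \(|l|\le K\) force \(l\in\{0,\pm m\}\).

\textbf{Polar atoms.} Let \(\Gamma\) be a polar atom cluster, \(j\in\Gamma\), and \(m\) a good prime. Suppose that \(p_{j'l}\), with \(j'\) polar and \(|l|\le K\), is within logarithmic distance \(N^{-10}\) of \(p_{jm}\). Then \(p_{j'l}\) is not real, so \(l\ne0\), and
\[
\bigl|(\omega_{j'}/\omega_j)(b_j+2\pi im)-(b_{j'}+2\pi il)\bigr|\le N^{-9.5}.
\]
Hence \(l=\pm m\), \(\omega_{j'}/\omega_j=\pm1+O(N^{-9.5})\), and \(b_{j'}=\pm b_j+O(N^{-9})\). The two atoms therefore belong to one family, which excludes the minus sign. Thus \(l=m\) and \(j'\in\Gamma\). The terms indexed by \((j,m)\), \(j\in\Gamma\), consequently form a union of clusters of \(u^{\rm pol}\).

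Put \(y_j=\omega_\Gamma c_j-b_\Gamma\), \(y'_j=\omega_\Gamma/\omega_j-1\), and \(p_{\Gamma m}=(b_\Gamma+2\pi im)/\omega_\Gamma\). Test those clusters against \(\omega_\Gamma p\,(\omega_\Gamma(p-p_{\Gamma m}))^d\), where \(p=1/z\). This gives
\[
\Bigl|\sum_{j\in\Gamma}a_j(1+y'_j)(y_j+2\pi imy'_j)^d\Bigr|\le N^2|p_{\Gamma m}|^kE(k)\qquad(0\le d<2n).
\]
The sum is a polynomial in \(m\) of degree at most \(d\). Lagrange interpolation at \(2n\) good primes below \(2K/3\) bounds its coefficients, and hence all mixed moments in \((y,y')\) of degree below \(2n\), with a loss \(N^{Cn}\). Lemma 3.1 in the coordinates \((y,y')\) now gives
\[
M_\Gamma|\omega_\Gamma|^k\le N^{Cn}|b_\Gamma+4\pi iK/3|^kE(k). \tag{8}
\]
The omitted terms \(|m|>K\) contribute at most \(NM_\Gamma|\omega_\Gamma|^k|b_\Gamma+2\pi iK|^{-k}\). By (8), this is at most \(N^{Cn}e^{-\kappa NK^2/L^2}E(k)\), as required.

\textbf{Exponential atoms.} Let \(B\) be the set of exponential atoms in one band. Put \(\rho_j=e^{-b_j}\) and
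\[
S(l)=\max_{0\le\alpha<n}\Bigl|\sum_{j\in B}a_j(\omega_j/\omega_B)^\alpha\rho_j^l\Bigr|.
\]
For a good prime \(m\), the terms indexed by \((j,m)\), \(j\in B\), again form a union of clusters. Therefore \(S(m)|m\omega_B|^k\le Cn\,k!\,E(k)\).

Choose distinct good primes \(m_\nu\in[K-K/(40n),K]\), one for each distinct value of \(\rho_j\) on \(B\). For \(l>K\), Cramer's rule gives
\[
\rho_j^l=\sum_\nu\pm\frac{s_{\mu_\nu}}{s_\mu}\,\rho_j^{m_\nu}\qquad(j\in B).
\]
Here the Schur polynomials are evaluated at those positive values, and the partition \(\mu_\nu\) contains \(\mu\) and has \(l-m_\nu\) more boxes. Pieri's rule says that \(s_\mu s_{(1)}\) is the sum of the Schur polynomials obtained by adding one box \cite[I.5]{Ma}. It follows that \(s_{\mu_\nu}/s_\mu\le(n\max_j\rho_j)^{l-m_\nu}\).

Moreover, \((l/m_\nu)^k\le e^{(l-m_\nu)k/m_\nu}\), and the choice of \(W\) gives \(b_j-k/m_\nu\ge N/(25nK)\). Thus
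\[
S(l)|l\omega_B|^k\le e^{-(l-K)N^{0.9}}k!\,E(k)\qquad(l>K). \tag{9}
\]
By Lemma 3.1, \(|\sum_{j\in B}a_j\rho_j^l(l\omega_j)^k|\le N^{Cn}S(l)|l\omega_B|^k\). Summing over \(l>K\) finishes the first estimate in (7).

For the second estimate, split each group in (3) into its exponential atoms and whole atom clusters. Use (9) with \(l=N+\beta\) for the former. Use (8) for polar clusters, and \(M_\Gamma|\omega_\Gamma|^k\le b_\Gamma^kE(k)\le N^kE(k)\) for intermediate clusters.
\end{proof}

\subsection{Selection of a dominant radius}

By (7), \(E>0\), and Theorem 2.3 follows if \(|u_k|\ge e^{-N}E(k)\) for some integer \(k\in W\). Through Section 3.5 we assume, for a contradiction, that
\[
|u_k|<e^{-N}E(k)\qquad(k\in W\cap\mathbb Z). \tag{10}
\]
Extend the envelopes to real \(k\) by the gamma function, and put \(Q=N/n^3\).

\begin{lemma}[Dominance of intermediate atoms]
After multiplying \(f\) and its variable by nonzero real constants, there are an intermediate cluster \(\Gamma_*\) and an interval \([\xi_0-4Q,\xi_0+4Q]\subset W\) such that \(c_{\Gamma_*}=M_{\Gamma_*}=1\) and
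\[
E^{\rm int}(k)=1,\qquad E(k)\le e^{N^{0.01}}\qquad(|k-\xi_0|\le4Q). \tag{11}
\]
\end{lemma}

\begin{proof}
Mark the at most \(2P\) points of \(W\) where the maximizing cluster of \(E^{\rm pol}\) or \(E^{\rm exp}\) changes. If both envelopes are nonzero, also mark the points where \(|\log(E^{\rm pol}/E^{\rm exp})|\le P^2\). On \(W\), the second derivative of \(\log k!\) lies between \(1/(3N)\) and \(1/N\). Each pair of clusters therefore accounts for at most two intervals of length \(CP\sqrt N\). Consequently, every subinterval of \(W\) of length \(P^4\sqrt N\) contains an unmarked interval \([k,k+P]\) with \(k\) an integer.

On such an interval, unless both envelopes vanish, one exceeds \(e^{P^2}\) times the other and has a fixed maximizing cluster. Apply Lemma 3.2 to that cluster. At the resulting \(k'\), estimates (7) and (10) show that \(u_{k'}^{\rm int}\) has at least half the modulus of the dominant truncated sum. Since \(N^{CP}\le e^{P^2}\), we obtain \(E(k')\le e^{P^2}E^{\rm int}(k')\). This also holds when both envelopes vanish.

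In particular \(E^{\rm int}>0\). A single cluster \(\Gamma_*\) maximizes it on an interval of length \(N/(10n^2)\), whose midpoint we call \(\xi_0\). Replace \(f(z)\) by \(f(c_{\Gamma_*}z)/M_{\Gamma_*}\). This preserves the \(b_j\), the clusters, (10), and the first estimate in (7), and it makes \(E^{\rm int}=1\) on that interval.

The logarithm of each nonzero term defining \(E\) is at most \(P^2\) at the points \(k'\) in this interval, and its second derivative is at least \(-1/N\). Between these points it is at most \(P^2+P^8\le N^{0.01}\).
\end{proof}

Put \(r_0=N^{-3/4}\). Retain the following clusters:
\begin{itemize}
\item clusters of \(u^{\rm pol}\) whose base pole \(1/z_\Gamma\) has modulus within \(r_0\) of \(1\);
\item intermediate clusters with \(\bigl||c_\Gamma|-1\bigr|\le r_0\);
\item clusters of \(k!\,u_k^{\rm exp}\) whose base node \(\lambda\) satisfies \(\bigl||\lambda|-\xi_0\bigr|\le3Q\).
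\end{itemize}
For \(|k-\xi_0|\le2Q\), compare each discarded term of \(E\) with its values at \(\xi_0\pm3Q\). By (11), it is at most \(\exp(N^{0.01}-\kappa Qr_0)\) or \(\exp(N^{0.01}-\kappa Q^2/N)\), and hence at most \(e^{-N^{0.24}}\). Also by (11), retained masses are at most \(e^{3N^{1/4}}\) in the first two cases and at most \(Ne^{N^{0.01}-|\lambda|}\) in the third.

Let \(F(z)=\sum_k v_kz^k\) be the sum of the generating functions of the retained terms. These have the forms \(A/(1-z/p)\), \(a_j\varphi(b_j-\omega_jz)\), and \(Ae^{\lambda z}\). The mass bounds give \(|F|\le e^{4N^{1/4}}\) on \(|z|\le1-2r_0\). Together with (7) and (10), this yields
\[
|v_k|\le e^{4N^{1/4}}(1-2r_0)^{-k}\quad(k\ge0),\qquad
|v_k|\le e^{-\kappa KN^{0.2}}\quad(|k-\xi_0|\le2Q). \tag{12}
\]

\subsection{Localization by wave packets}

Put \(r=n^7/N\), \(Y=N^{-0.4}\), \(\eta=N^{-0.02}\), and \(\gamma_j=c_j-1\). The \emph{core} consists of the intermediate clusters with \(|\gamma_\Gamma|\le r/3\). It contains \(\Gamma_*\), and its atoms satisfy \(\sqrt KN^{0.4}\le\omega_j\le2N/K\). Define
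\[
\mathcal H=\{2\pi/|\omega_j|:\ j\text{ polar},\ |\gamma_j|\le N^{-1/2}\},\qquad
\Omega=\{|\omega_j|:\ j\text{ exponential},\ |\omega_j|\ge q/K\}.
\]
The gaps chosen in Section 3.2 give, for every core atom \(j\),
\[
h\ge(1+n^{-2})\,2\pi/\omega_j\quad(h\in\mathcal H),\qquad
\omega\ge(1+n^{-2})\,\omega_j\quad(\omega\in\Omega). \tag{13}
\]

Call \((\xi,y,\Delta)\) \emph{admissible} if
\[
|\xi-\xi_0|\le Q,\qquad Y/2\le y\le2Y,\qquad N^{0.64}\le\Delta\le N^{0.76},
\]
and all the numbers \(y/h\) (\(h\in\mathcal H\)) and \(\xi/\omega\) (\(\omega\in\Omega\)) have distance at least \(\eta\) from the positive integers. With \(h_j=2\pi/\omega_j\), define
\begin{align*}
V(\xi,y,\Delta)&=\sum_{j\text{ core}}a_j\sum_{l\in\mathbb Z}
\exp\Bigl(-l\omega_j\gamma_j+iy(l\omega_j-\xi)-\frac{(l\omega_j-\xi)^2}{2\Delta^2}\Bigr) \tag{14}\\
&=\sqrt{2\pi}\,\Delta\sum_{j\text{ core}}\frac{a_j}{\omega_j}\sum_{l\in\mathbb Z}
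\exp\Bigl(-\xi(\gamma_j+ilh_j)+\frac{\Delta^2}{2}\bigl(\gamma_j+i(lh_j-y)\bigr)^2\Bigr). \tag{15}
\end{align*}
The two forms agree atom by atom, by Poisson summation.

\begin{lemma}[Small wave packet coefficients]
Every admissible triple satisfies \(|V|\le e^{-n^4/2}\).
\end{lemma}

\begin{proof}
Put \(\epsilon=N^{-0.7}\), and let \(\mathcal R\) be the rectangle \(|\operatorname{Re}z-1|\le\epsilon\), \(|\operatorname{Im}z-y|\le N^{-0.45}\). Set
\[
\psi(z)=\exp\bigl(-\xi(z-1)+\tfrac12\Delta^2(z-1-iy)^2\bigr),\qquad
\Lambda g=\frac1{2\pi i}\int\psi g\,dz,
\]
where the integral runs up the left side of \(\mathcal R\). On \(\mathcal R\), we have \(|\psi|\le\exp(-\xi(\operatorname{Re}z-1)+N^{0.12})\) and \(\log|z|\le\operatorname{Re}z-1+CY^2\). On the horizontal sides, \(|\psi|\le e^{-N^{0.37}}\).

\textbf{Taylor expansion.} For \(k>\xi_0+2Q\), estimate \(\Lambda z^k\) on the left side. For \(k<\xi_0-2Q\), move the contour to the other three sides. In both cases (12) gives
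\[
|v_k\Lambda z^k|\le\exp\bigl(CN^{1/4}-|k-\xi|\epsilon/2\bigr),
\]
and \(|k-\xi|\epsilon\ge N^{0.3}/n^3\). For the remaining \(k\), moving the vertical part to \(\operatorname{Re}z=1\) gives \(|\Lambda z^k|\le e^{CN^{0.2}}\). Hence \(|\Lambda F|\le e^{-\kappa KN^{0.2}}\).

\textbf{Individual terms.} No retained pole lies in the concentric rectangle of twice the size. Indeed, such a pole would put some \(y/h\), \(h\in\mathcal H\), within \(C\sqrt KN^{-0.05}<\eta\) of a positive integer. The functions \(1/(1-z/p)\), and the intermediate atoms with center near \(-1\), are therefore holomorphic and at most \(N\) on \(\mathcal R\). Moving the contour to the right shows that their clusters contribute \(O(e^{-N^{0.29}})\) to \(\Lambda F\).

For \(|\operatorname{Im}\lambda|\le1\), extending the integral to the whole vertical line gives
\[
\sqrt{2\pi}\,\Delta\,\Lambda e^{\lambda z}
=\exp\Bigl(\lambda+iy(\lambda-\xi)-\frac{(\lambda-\xi)^2}{2\Delta^2}\Bigr)
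+O\bigl(e^{(1-\epsilon)\operatorname{Re}\lambda-N^{0.37}}\bigr). \tag{16}
\]
A retained exponential node \(\lambda=l\omega_j\) has \(|\lambda|\ge q\) and \(l\le K\), so \(|\omega_j|\in\Omega\). Admissibility gives \(|\lambda-\xi|\ge\eta N/K\). By (16), these clusters also contribute \(O(e^{-N^{0.29}})\).

For intermediate atoms with center near \(1\), expand \(\varphi(b-\omega z)=\sum_{l\ge1}e^{-lb}e^{l\omega z}\) and apply (16) for \(l\le N^2\). The rest of this series contributes \(O(e^{-N^{0.4}})\), as do the Gaussian terms in (14) with \(l\le0\) or \(l>N^2\). Thus (14), summed over all retained intermediate clusters with center near \(1\), has modulus at most \(e^{-\kappa KN^{0.2}}\).

\textbf{Removal of clusters outside the core.} On such a cluster, the inner sum in (14) is at most \(N\exp(-\xi\gamma_\Gamma+C\Delta^2\gamma_\Gamma^2)\). By (11), \(M_\Gamma\le e^{k\gamma_\Gamma}\) for \(k=\xi\pm3Q\). Since \(C\Delta^2r_0\le Q\), the cluster contributes at most \(Ne^{-2Q|\gamma_\Gamma|}\le Ne^{-2n^4/3}\).
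\end{proof}

\subsection{Sieving the intermediate scales}

\begin{proof}[Proof of Theorem 2.3]
We construct admissible triples that cannot all satisfy Lemma 3.7. Put \(\tau=N^{-0.35}\), \(\theta=n^{-21}\), and \(s_1=\xi_0Y\).

\textbf{Choice of primes.} Each core atom \(j_0\) determines one of two modes. The mode specifies spacings \(x_j\) for all core atoms, two sets of obstacles, and a location \(X_0(\xi)\):
\[
\begin{array}{c|c|c|c|c|c}
\text{mode}&\text{condition}&x_j&\text{obstacles}&\text{dual obstacles}&X_0(\xi)\\ \hline
\text{frequency}&\omega_{j_0}\ge N^{0.7}&\omega_j&\Omega&\mathcal H&\xi\\
\text{pole}&\omega_{j_0}<N^{0.7}&h_j&\mathcal H&\Omega&s_1/\xi
\end{array}
\]
The \emph{dual spacings} are \(x_j^*=2\pi/x_j\). In both modes, \(\kappa\sqrt K\le X_0(\xi)/x_{j_0}\le CN^{0.3}\) when \(|\xi-\xi_0|\le Q\).

Consider all triples \((j_0,\xi_1,d)\) with \(\xi_1\in\xi_0(1+\theta\mathbb Z)\), \(|\xi_1-\xi_0|\le Q/2\), and \(d\) an integer in \([1,n^5]\). For each, put \(M=dX_0(\xi_1)/x_{j_0}\) and choose a prime \(m\in[M,(1+\theta)M]\) such that
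\[
\Bigl|\frac{mx_{j_0}}{dx'}-l\Bigr|<2\eta\ \Longrightarrow\ m\mid l
\qquad\text{for every spacing or obstacle }x'. \tag{17}
\]
This is possible because \(M\ge\kappa n^{65}\). The interval contains at least \(\theta M/(2\log M)\) primes, and Lemma 3.4 excludes at most \(2n(1+54\eta M)\) of them.

Next choose \(s_0\in[s_1,(1+\theta)s_1]\) such that, for all these triples,
\[
\dist\Bigl(\frac{s_0d}{mx_{j_0}x^*},\mathbb Z_{>0}\Bigr)\ge2\eta
\qquad\text{for every dual spacing or dual obstacle }x^*. \tag{18}
\]
There are at most \(2n^{28}\) conditions, and each excludes a proportion at most \(C\eta/\theta\) of the interval. Hence \(s_0\) exists.

\textbf{An extremal packet.} Put \(t_j=\log\omega_j\) for core atoms, and call the \(n^3\tau\)-components of \(\{t_j\}\) \emph{blocks}. Each block \(\cC\) is a union of atom clusters. For real \(t,s,\xi\), set
\[
G_\cC(t,s,\xi)=\sum_{j\in\cC}a_j\omega_j^{-1/2}
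\exp\Bigl(-\xi\gamma_j+is(t_j-t)-\frac{(t_j-t)^2}{2\tau^2}\Bigr),
\]
and write \(D(s,\xi)=\tau|s-s_0|+r|\xi-\xi_0|\). Since \(M_\Gamma\le e^{\xi_0\gamma_\Gamma}\) by (11),
\[
|G_\cC(t,s,\xi)|\le\exp\Bigl(\frac{D(s,\xi)}2-\frac{\dist(t,\cC)^2}{3\tau^2}\Bigr). \tag{19}
\]
Thus \(|G_\cC|e^{-D}\) attains a maximum \(\mathcal N\) over \(\cC,t,s,\xi\).

Let \(G_\cC[\Theta]\) denote the same sum with its \(j\)th term multiplied by \(\Theta((t_j-t)/\tau,\gamma_j/r)\). If \(\dist(t,\cC)\le n^3\tau\) and \(\Theta(u,v)\) is holomorphic for \(|u|,|v|\le n^7\), we claim that
\[
|G_\cC[\Theta](t,s,\xi)|\le C\mathcal Ne^{D(s,\xi)}\sup|\Theta|. \tag{20}
\]
Indeed, \(G_\cC(t,s+\alpha/\tau,\xi+\beta/r)\) is at most \(\mathcal Ne^{D(s,\xi)+2}\) for \(\alpha,\beta\in[-1,1]\). In each variable it is an exponential sum with exponents of modulus at most \(2n^4\). Repeated use of Lemma 3.3 gives \(|G_\cC[u^av^b]|\le(Cn^6)^{a+b}\mathcal Ne^{D+2}\). Summing the Taylor series of \(\Theta\) proves (20).

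Apply (20) at \((\log\omega_{\Gamma_*},s_0,\xi_0)\) to the block containing \(\Gamma_*\). Take for \(\Theta\) the monomials of degree less than \(n\) in each of \(\log\omega=t+\tau u\) and \(b=e^{t+\tau u}(1+rv)\). The resulting sums are at most \(N^{Cn}\mathcal N\). The factor multiplying \(a_j\) in \(G_\cC\) has modulus at least \(1/N\) on \(U_{\Gamma_*}\). Given a test function \(\Phi\) for \(M_{\Gamma_*}\), interpolate \(\Phi\) divided by this factor on \(\Gamma_*\), and zero on the other clusters of the block. Lemma 3.1 gives \(1=M_{\Gamma_*}\le N^{Cn}\mathcal N\), so \(\mathcal N\ge e^{-n^2}\).

From now on, let \((\cC_*,t,s,\xi)\) be a maximizer and put \(G_*=|G_{\cC_*}(t,s,\xi)|\). By (19) and maximality,
\[
G_*\ge e^{-n^2},\qquad D(s,\xi)\le2n^2,\qquad \dist(t,\cC_*)\le2n\tau,\qquad |G_\cC(\,\cdot\,,s,\xi)|\le G_*. \tag{21}
\]

\textbf{Admissible tests.} Choose \(j_0\in\cC_*\) with \(|t-t_{j_0}|\le2n\tau\), and a grid point \(\xi_1\) within \(\theta\xi_0\) of \(\xi\). Work in the mode of \(j_0\). Put \(x=e^t\) in frequency mode and \(x=2\pi e^{-t}\) in pole mode, so that \(x/x_{j_0}=1+O(n\tau)\).

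Fix \(d\le n^5\), and let \(m\le CdN^{0.3}\) be the prime chosen for \((j_0,\xi_1,d)\). Set
\[
X=mx/d,\qquad X^*=s/X,\qquad
(\xi',y,\Delta)=\begin{cases}(X,X^*,\tau X),&\text{frequency mode},\\ (X^*,X,1/(\tau X)),&\text{pole mode}.\end{cases}
\]
Then \(\xi'=\xi(1+O(\theta))\), and the three parameters lie in the admissible ranges. By (21), \(X^*\) differs from \(s_0d/(mx_{j_0})\) by a factor \(1+O(n^2N^{-1/4})\). Hence (18) gives
\[
\dist(X^*/x^*,\mathbb Z_{>0})\ge\eta\qquad\text{whenever }X^*/x^*\le N^{0.225}. \tag{22}
\]
This covers all dual obstacles, for which \(X^*/x^*\le CK\).

For an obstacle \(x'\), we also have \(X/x'\le CK\). If this ratio were within \(\eta\) of an integer \(l\ge1\), then (17) would force \(l\ge m\). But (13) gives \(mx_{j_0}/(dx')<m-1\). So \((\xi',y,\Delta)\) is admissible, and \(|V(\xi',y,\Delta)|\le e^{-n^4/2}\).

\textbf{Evaluation of a test.} Use (14) in frequency mode and (15) in pole mode. They take the common form
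\[
V=A\sum_{j\text{ core}}a_j\omega_j^{-1/2}\sqrt{x_j/X}\,\sum_{l\in\mathbb Z}\Psi(lx_j/X-1,\gamma_j), \tag{23}
\]
where, respectively,
\begin{align*}
A&=\sqrt X,&\Psi(\delta,\gamma)&=\exp\bigl(-\xi'\gamma(1+\delta)+is\delta-\delta^2/(2\tau^2)\bigr),\\
A&=e^{-is}\Delta\sqrt X,&\Psi(\delta,\gamma)&=\exp\bigl(-\xi'\gamma-is\delta+(\Delta\gamma+i\delta/\tau)^2/2\bigr).
\end{align*}
In both cases \(|A|\ge1\). For tail estimates we use \(M_\Gamma e^{-\xi'\gamma_\Gamma}\le e^{3n^2}\) and \(\Delta r\le N^{-0.2}\).

Call a block \emph{dense} if \(X/x_j\ge N^{0.38}\) for one of its atoms. Evaluate dense blocks with the other of the formulas (14), (15). Its Gaussian factors are
\[
\exp\Bigl(-\tfrac12(2\pi\tau X/x_j)^2\,(l-X^*/x_j^*)^2\Bigr).
\]
Here \(2\pi\tau X/x_j\ge N^{0.03}\), and \(X^*/x_j^*=sx_j/(2\pi X)\) lies in \([1,N^{0.22}]\). By (22), dense blocks contribute at most \(e^{-\kappa N^{0.02}}\).

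For \(l\ge1\), let \(T_l=\log(X/l)\) in frequency mode and \(T_l=\log(2\pi l/X)\) in pole mode. Call \((\cC,l)\) a \emph{hit} if \(\cC\) is not dense and \(\dist(T_l,\cC)\le n^3\tau/2\). All remaining terms of (23) that are not hits have \(|lx_j/X-1|\ge n^3\tau/3\). Together they contribute at most \(e^{-\kappa n^6}\).

At a hit, \(lx_j/X=e^{\pm(t_j-T_l)}\). Here and below the upper sign refers to frequency mode. The hit contributes \(Al^{-1/2}G_\cC[\Theta](T_l,s,\xi)\), where
\[
\Theta(u,v)=e^{\pm\tau u/2}\,\Psi(e^{\pm\tau u}-1,rv)\exp(\xi rv-is\tau u+u^2/2).
\]
For \(|u|,|v|\le n^7\), Taylor expansion of \(e^{\pm\tau u}\) gives
\[
|\Theta-1|\le C\theta n^{14}+Cn^{21}(s\tau^2+\tau+\Delta r)\le Cn^{-7},
\]
since \(s\tau^2=O(N^{-0.1})\). Combining (20), (21), and Lemma 3.7, we obtain
\[
\sum_{\text{hits }(\cC,l)}\sqrt{m/l}\,\bigl(G_\cC(T_l,s,\xi)+O(n^{-7}G_*)\bigr)=O(e^{-n^3}). \tag{24}
\]

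\textbf{M\"obius inversion.} The hits of one block have comparable indices \(l\le2N^{0.38}\), and their number is at most \(1+Cn^4\tau l\). Hits with \(l>N^{0.32}\) therefore contribute to (24) at most
\[
Cn\sqrt m\,\bigl(N^{-0.16}+n^4\tau N^{0.19}\bigr)G_*\le Cn^8N^{-0.01}G_*.
\]
Each block has at most one hit with \(l\le N^{0.32}\). At such a hit, \(|mx_{j_0}/(dx_j)-l|\le Cn^4\tau l<2\eta\) for \(j\in\cC\). By (17), \(l=\nu m\) for an integer \(\nu\ge1\), and then \(T_l=t\mp\log(d\nu)\).

For integers \(1\le k\le N^{0.01}\), let \(g(k)\) be the sum of \(G_\cC(t\mp\log k,s,\xi)\) over the blocks within \(n^3\tau/2\) of \(t\mp\log k\). This definition does not depend on \(d\). Each block occurs for at most one \(k\), and \(|g(1)|=G_*\) by (21). Every block occurring in \(g(d\nu)\) gives a hit with \(l=\nu m\le CN^{0.31}\). The hits with \(l\le N^{0.32}\) and \(d\nu>N^{0.01}\) contribute at most \(Cn^4N^{-0.005}G_*\). Thus (24) becomes
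\[
\Bigl|\sum_{\nu\le N^{0.01}/d}\nu^{-1/2}g(d\nu)\Bigr|\le Cn^{-6}G_*\qquad(1\le d\le n^5).
\]

Multiply the sum by \(\mu(d)d^{-1/2}\), where \(\mu\) is the M\"obius function, and add over \(d\). The coefficient of \(k^{-1/2}g(k)\) is \(\sum_{d\mid k,\,d\le n^5}\mu(d)\). It equals \(1\) for \(k=1\), vanishes for \(1<k\le n^5\), and is \(O(k^{1/4})\) by the divisor bound. Since there are at most \(n\) blocks,
\[
G_*\le Cn^{-3}G_*+Cn\cdot n^{-5/4}G_*.
\]
This is impossible for large \(n\). Hence (10) is false, and (4) follows.
\end{proof}

\subsection{Order reduction via Rolle's theorem}

\begin{proof}[Proof of Theorem 2.2]
Fix \(J\), and form an approximant \(g\) from (2). For a far atom, replace \(\varphi(b)\) by \(\sum_{1\le l\le N^3}e^{-lb}\). For a near atom, replace it by \(1/b\) plus the Taylor polynomial of degree \(N^3\) of \(\varphi(b)-1/b\), which is holomorphic in \(|b|<2\pi\).

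Let \(N\le k\le2N\). The \(k\)th derivative of a far remainder is \(\omega^k\rho^NR(\rho)\), where \(\rho=e^{-b}\) and \(R(\rho)=\sum_{l>N^3}l^k\rho^{l-N}\). We have \(|R|\le e^{-N^3/3}\) for \(|\rho|\le2/3\). The \(k\)th derivative of a near remainder is \(\omega^k\widetilde R(b)\), and Cauchy's estimate gives \(|\widetilde R|\le e^{-N^3/3}\) for \(|b|\le3\). Apply Lemma 3.1 in each group, in the variables \((\omega/\omega_B,\rho)\) or \((\omega/\omega_B,b)\). By (3),
\[
|f^{(k)}-g^{(k)}|\le e^{-N^3/4}\mathcal E_k\qquad\text{on }J. \tag{25}
\]

Consider
\[
H_k(x)=\Bigl(g^{(k)}(x)^2-\tfrac14e^{-2N^2}\mathcal E_k(x)^2\Bigr)\prod_j(x-c_j)^{2k+2}.
\]
By (4) and (25), the sets \(\{x\in J:H_k(x)>0\}\) cover \(J\), and \(f^{(k)}\) has no zero on the \(k\)th set.

Each \(H_k\) has the form \(\sum_\nu p_\nu(x)e^{\lambda_\nu x}\), with real \(\lambda_\nu\) and \(\sum_\nu(1+\deg p_\nu)\le N^C\). Such a function either vanishes identically or has fewer than \(\sum_\nu(1+\deg p_\nu)\) real zeros \cite[Part V, Problem 75]{PS}. Hence \(J\) is covered by at most \(N^C\) intervals, on each of which some derivative of \(f\) of order between \(N\) and \(2N\) does not vanish. Since \(N>2n\), Rolle's theorem allows \(f^{(k_0)}-p\) at most \(2N\) zeros on each interval, counted with multiplicity.

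At a finite endpoint of \(J\) where \(f\) is analytic, (4) holds for some \(k\) by continuity, and \(\mathcal E_k\) is positive there. So a zero at that endpoint has multiplicity at most \(2N\). Summing over the at most \(3n+1\) intervals \(J\) proves the theorem.
\end{proof}

\section{Decision boundaries and products of binomials}

Restricting a network to a line typically produces irrational slopes, even when its weights are rational. Theorem 2.2 applies to all these restrictions with the same constant.

\begin{corollary}[Area of decision boundaries]
Let \(n,d\ge2\), and let \(f(x)=a_0+\sum_{j=1}^na_j\sigma(w_j\cdot x+b_j)\) be a nonzero function on \(\mathbb R^d\), with arbitrary real parameters. For every ball \(B\),
\[
\operatorname{vol}_{d-1}(\{f=0\}\cap B)\le n^C\operatorname{vol}_{d-1}(\partial B),
\]
where \(\operatorname{vol}_{d-1}\) is Hausdorff measure and \(C\) is absolute.
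\end{corollary}

\begin{proof}
The zero set of a nonzero real analytic function is countably \((d-1)\)-rectifiable and has Lebesgue measure zero. Almost every line is therefore not contained in it, and meets it in at most \(Z(n)\) points. Almost every line meeting \(B\) meets \(\partial B\) twice. Crofton's formula \cite[3.2.26]{Fd} expresses both measures as the same multiple of the integral, over all lines, of the number of intersection points.
\end{proof}

\begin{corollary}[Products of binomials]
Let \(n\ge2\), let \(f_j,g_j\) be real polynomials with at most two monomials, and let \(\alpha_j,\beta_j\) be positive integers. If \(\prod_{j=1}^nf_j^{\alpha_j}-\prod_{j=1}^ng_j^{\beta_j}\) is not the zero polynomial, it has at most \(n^C\) distinct real roots.
\end{corollary}

\begin{proof}
By symmetry it suffices to count positive roots, and we may assume that no factor is identically zero. Let \(R\) be the quotient of the two products, and put \(h(x)=\frac{d}{dx}\log|R(e^x)|\). Each binomial contributes to \(h\) a constant plus a multiple of \((e^{w(c-x)}\pm1)^{-1}\). Thus \(h\in\mathcal V_{4n}\) by (1).

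The factors have at most \(2n\) distinct positive roots in total. If \(h\equiv0\), then \(R\) is a constant different from \(1\), and there are no further roots. Otherwise \(h\) has at most \((4n)^C\) zeros. Apply Rolle's theorem to \(\log|R(e^x)|\) on each of the intervals cut out by the roots of the factors.
\end{proof}

\section{Conclusion}

A nonzero sum of \(n\) logistic or hyperbolic tangent units has polynomially many real zeros, uniformly over all real parameters. The proof finds at each point a high derivative that controls the coefficients, approximates that derivative by an expression of polynomial size, and applies Rolle's theorem.

The true order of \(Z(n)\) remains open. A nontrivial combination of \(\tanh x,\dots,\tanh nx\) can vanish at \(n-1\) prescribed positive points, so \(Z(n)\ge2n-1\) by oddness. Our exponent is far from this lower bound. The argument also leaves open polynomial bounds for Betti numbers with two or more inputs and unrestricted weights, and the analogue of Corollary 4.2 for trinomials, whose zeros need not lie on arithmetic progressions in the variable \(x\).

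\begin{thebibliography}{99}
\bibitem{BS} M. Bianchini and F. Scarselli, On the complexity of neural network classifiers: a comparison between shallow and deep architectures, \emph{IEEE Trans. Neural Netw. Learn. Syst.} 25 (2014), 1553--1565.
\bibitem{BKLNZ} G. Binyamini, A. Kiro, A. Logunov, D. Novikov, and D. Zakharov, Estimating the number of real zeros of linear combinations of radicals of polynomials, arXiv:2609.02871.
\bibitem{BGMP} I. Bioli, I. C. Gonnella, C. Marcati, and F. Pichi, Irreducible shallow tanh neural networks are a manifold, arXiv:2611.30553.
\bibitem{BE} P. Borwein and T. Erd\'elyi, \emph{Polynomials and Polynomial Inequalities}, Springer, 1995.
\bibitem{Fd} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{Fe} C. Fefferman, Reconstructing a neural net from its output, \emph{Rev. Mat. Iberoamericana} 10 (1994), 507--555.
\bibitem{Gh} B. Gharesifard, On the topology of neural network superlevel sets, arXiv:2603.02973.
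\bibitem{In} A. E. Ingham, On the difference between consecutive primes, \emph{Quart. J. Math.} 8 (1937), 255--266.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Kh} A. G. Khovanskii, \emph{Fewnomials}, Amer. Math. Soc., 1991.
\bibitem{KPT} P. Koiran, N. Portier, and S. Tavenas, A Wronskian approach to the real \(\tau\)-conjecture, \emph{J. Symbolic Comput.} 68 (2015), 195--214.
\bibitem{LL} P. Lezeau and M. Lotz, Tubular neighbourhoods of Pfaffian sets and applications to neural networks, arXiv:2607.08370.
\bibitem{LW} C. Li and Q. Wang, Interval inverse inequalities for multiscale kernel primitives with positive exponential spectra, arXiv:2610.07612.
\bibitem{Ma} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford Univ. Press, 1995.
\bibitem{PS} G. P\'olya and G. Szeg\H{o}, \emph{Problems and Theorems in Analysis II}, Springer, 1976.
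\bibitem{Tu} P. Tur\'an, \emph{On a New Method of Analysis and Its Applications}, Wiley, 1984.
\end{thebibliography}

\end{document}
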